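\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\alg}{\textnormal{\textsc{alg}}}
\newcommand{\opt}{\textnormal{\textsc{opt}}}
\newcommand{\best}{\textnormal{\textsc{best}}}
\newcommand{\TS}{\textnormal{\textsc{Twin-Surrogate}}}
\newcommand{\Red}{\textnormal{\textsc{Twin-Reduce}}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title{Black-Box Reductions for Non-Monotone Submodular Objectives:\\ A Tight Factor of Four}
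\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Approximation algorithms for monotone submodular maximization have been extended to non-monotone objectives one at a time, each extension relying on the particular algorithm or constraint. We ask whether this can be done once and for all, and we show that it can. For every downward-closed constraint, a single call to an arbitrary $\alpha$-approximation algorithm for monotone submodular objectives gives a randomized $(4+\eps)\alpha$-approximation for non-negative submodular objectives, with polynomial overhead in the value query model. To our knowledge, no black-box reduction with a constant loss was known.

The reduction rests on a structural fact. The monotone closure $\hat v(S)=\max_{T\subseteq S}v(T)$ of a non-negative submodular function need not be submodular, but it is always within a factor of $4$ of a monotone submodular function. We obtain this function by averaging over random splits of a set and minimizing over supersets. As applications, we get constant-factor algorithms for weighted Nash social welfare and for maximin shares with non-monotone submodular valuations, using only value queries.

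Finally, we show that $4$ is the right constant. The structural fact fails for every smaller factor, already for cut functions of acyclic digraphs. Moreover, for every $\alpha>1$, a black-box reduction needs exponentially many calls to guarantee any fixed ratio below $4\alpha$. We also determine the optimal loss for every value of the monotonicity ratio of the objective.
\end{abstract}

\section{Introduction}\label{sec:intro}

We study the maximization of a non-negative submodular function $v$ over a family $\I$ of feasible sets that is closed under taking subsets. The problem comes in two versions. In the \emph{monotone} version, adding elements to a set never lowers its value. In the \emph{non-monotone} version it may, as happens with cut functions, mutual information, and objectives that penalize redundancy.

The monotone version is usually solved first, and the non-monotone version then needs a separate argument. Several techniques are available for this, but each depends on the analysis of the monotone algorithm or on the structure of $\I$. This leaves a basic question.
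\begin{quote}
\emph{Does a constant-factor approximation for monotone submodular objectives over $\I$ always yield one for non-monotone submodular objectives over $\I$? If so, how much must be lost?}
\end{quote}

There is an obvious attempt. Since $\I$ is downward closed, replacing $v$ by its \emph{monotone closure} $\hat v(S)=\max_{T\subseteq S}v(T)$ does not change the optimum. However, $\hat v$ may fail to be submodular, even if $v$ is a cut function. Amanatidis, Birmpas and Markakis \cite{ABM17} and Amanatidis, Kleer and Sch\"afer \cite{AKS19} both point to this as the reason why results for monotone submodular functions do not carry over. The closure is fractionally subadditive (XOS) \cite{GNS17}, and this is the property that is still used when non-monotone submodular functions are handled through their closure (see, e.g., \cite{ABL+26}). With value queries it is of little help, since XOS maximization is then hard to approximate within $n^{1/2-\eps}$ under a single budget constraint \cite{MSV08,Singer10}.

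\medskip\noindent\textbf{Our Contributions.}
We answer both parts of the question.
\begin{itemize}
\item We prove that the closure of every non-negative submodular function is within a factor of $4$ of a monotone submodular function. For the factor $4+\eps$, such a function can be constructed, with high probability, and evaluated in polynomial time (Theorem~\ref{thm:surrogate}).

\item We turn any $\alpha$-approximation algorithm for monotone objectives, under any downward-closed constraint, into a $(4+\eps)\alpha$-approximation algorithm for non-monotone objectives (Theorem~\ref{thm:main}). The monotone algorithm is called once, and nothing is assumed about how it works.

\item The reduction extends to problems with many agents. For non-monotone submodular valuations it gives a $(14.24+\eps)$-approximation for weighted Nash social welfare, and a $1/(12+\eps)$ fraction of every agent's maximin share (Section~\ref{sec:allocation}). We know of no earlier constant guarantee for either problem in the value query model.

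\item We prove matching lower bounds. The factor $4$ in the structural result is optimal (Theorem~\ref{thm:lb-surrogate}). For every $\alpha>1$, the ratio $4\alpha$ is optimal among all black-box reductions with subexponentially many calls, even if they know $v$ and have unlimited computational power (Theorem~\ref{thm:lb-blackbox}).

\item For objectives with monotonicity ratio $\mu$, the optimal loss is $4(1-\mu)$ if $\mu\le 1/2$ and $1/\mu$ otherwise (Sections~\ref{sec:partial} and~\ref{sec:lower}).
\end{itemize}

\noindent\textbf{Technical Challenges.}
Our construction bears a resemblance to the \textsc{Simultaneous Greedy} mechanism of Amanatidis, Kleer and Sch\"afer \cite{AKS19}. It distributes elements between two disjoint candidate solutions, and its analysis exploits the fact that two disjoint sets cannot both destroy the value of a third one. There the two candidates are built greedily and the argument is applied to one optimal solution. A black-box reduction has no control over how solutions are built. The only thing it chooses is the function that it hands to the monotone algorithm.

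In our construction, two disjoint candidates appear in the objective. We fix a random split of the ground set in advance. It cuts \emph{every} set $T$ into two disjoint candidates, and we score $T$ by their average value. Since the split does not depend on $T$, this score is submodular, which would be lost if we chose the best candidate for each $T$. The score is not monotone. The crucial point is that its expectation is large compared with $\hat v(T)$, and not just with $v(T)$, so no superset of a valuable set has a low score. We can thus replace the score of $S$ by the \emph{lowest} score of any superset of $S$. This operation gives monotonicity, preserves submodularity, and is computable by submodular function minimization. Applied directly to a cut function, it would return the zero function.

The lower bounds take more work, as they must rule out all monotone submodular functions, including those chosen adaptively. We use a tree in which each node loses value when its ancestors are selected. A set of siblings then keeps its full value, whereas no subset of a root-to-leaf path keeps much more than a quarter. Yet every monotone submodular function must value paths, per element, essentially as highly as sets of siblings. This lets a valid approximation algorithm answer with paths for exponentially long, while a feasible union of sibling sets stays hidden.

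\medskip\noindent\textbf{Related Work.}
Gupta et al.~\cite{GRST10} introduced the main framework for adapting monotone algorithms: run the algorithm repeatedly on disjoint sets, and apply unconstrained maximization to each output. The two-set inequality used in \cite{AKS19} and here already appears in their analysis. Feldman, Harshaw and Karbasi \cite{FHK23} refined both the repeated and the simultaneous approach, and Feldman and Ward \cite{FW26} recently used the former for matroid intersection. This framework runs the algorithm on the \emph{non-monotone} function, and needs its output $S$ to be competitive with $v(S\cup C)$ for feasible $C$. That does not follow from a guarantee on monotone inputs. Contention resolution schemes \cite{CVZ14} treat both versions, but require a tractable relaxation and a rounding scheme for the constraint. Mualem and Feldman \cite{MF22} introduced the monotonicity ratio and adapted a number of algorithms to it, noting that their adaptations are not black-box.

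The closest result to ours concerns \emph{symmetric} submodular functions. Such a function is monotone on a local optimum and on its complement, and Amanatidis, Birmpas and Markakis \cite{ABM17} use this to reduce to the (almost) monotone case at a loss of $2$. Their argument depends on symmetry. For well-studied constraints such as a matroid, tailored algorithms \cite{BF24,AD26} have better ratios than our reduction, and we do not improve on them.

Several of our ingredients are known. Feige, Mirrokni and Vondr\'ak \cite{FMV11} proved that a uniformly random subset is a $4$-approximation for the unconstrained problem, and Lemma~\ref{lem:twin} is their theorem applied to a restriction of $v$. Their bound was used to reason about the closure in \cite{GNS17,RS17}. Minimizing over supersets is a classical way to make a submodular function monotone \cite{Lovasz83}. A union bound over random sets, similar to that of Lemma~\ref{lem:sample}, is used by Chekuri, Ueltzen and Vondr\'ak \cite{CUV26}. Acyclic digraphs whose largest directed cut contains only about a quarter of the arcs are due to Alon et al.~\cite{ABGLS07}, and Lemma~\ref{lem:template} is a weighted variant of their construction. Hiding a random optimal solution is a standard way to prove query lower bounds (see, e.g., \cite{MSV08}). What is new is the resulting approximation of the closure, the reduction, and their optimality.

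\section{Preliminaries}\label{sec:prels}

Let $A$ be a ground set of $n$ elements. A function $v$ on $2^A$ is \emph{submodular} if $v(X)+v(Y)\ge v(X\cup Y)+v(X\cap Y)$ for all $X,Y\subseteq A$. It is \emph{monotone} if $v(X)\le v(Y)$ whenever $X\subseteq Y$, and \emph{normalized} if $v(\emptyset)=0$. We write $v(X\,|\,Y)=v(X\cup Y)-v(Y)$. All functions in this paper are non-negative. For such a submodular function,
\begin{equation}\label{eq:basic}
v(X\cup Y)\le v(X)+v(Y)\qquad\text{and}\qquad v(X\cap Y)\le v(X)+v(Y)\,.
\end{equation}
Algorithms access $v$ through \emph{value queries}, whose answers are rationals of polynomial length.

A \emph{constraint} is a non-empty family $\I\subseteq 2^A$ that contains all subsets of its members. We let $\opt(v,\I)=\max_{S\in\I}v(S)$. An algorithm is an \emph{$\alpha$-approximation}, for $\alpha\ge1$, if it returns a set $S\in\I$ with $\alpha\cdot\E(v(S))\ge\opt(v,\I)$.

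\begin{definition}
Let $\hat v(S)=\max_{T\subseteq S}v(T)$. A \emph{$\gamma$-surrogate} of $v$ is a monotone submodular function $u$ such that $\hat v(S)/\gamma\le u(S)\le\hat v(S)$ for all $S\subseteq A$.
\end{definition}

We rely on two standard results.

\begin{theorem}[\cite{IFF01,Schrijver00}]\label{thm:sfm}
A submodular function given by value queries can be minimized exactly in polynomial time.
\end{theorem}

\begin{lemma}[McDiarmid \cite{McDiarmid89}]\label{lem:mcd}
Let $Z$ be a function of $m$ independent random variables, such that changing any one of them changes $Z$ by at most $\tau>0$. For every $\lambda>0$, each of the events $Z\ge\E(Z)+\lambda$ and $Z\le\E(Z)-\lambda$ has probability at most $\exp(-2\lambda^2/(m\tau^2))$.
\end{lemma}

\noindent\textbf{Black-Box Reductions.}
For the lower bound we need a formal model, and we make it generous to the reduction.

\begin{definition}\label{def:blackbox}
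An \emph{$\alpha$-oracle} for $\I$ maps each monotone submodular function $g$ on $2^A$ to a set $X\in\I$ with $\alpha\cdot g(X)\ge\opt(g,\I)$. A \emph{black-box reduction} is a randomized procedure that knows $\alpha$ and all of $v$, has unlimited computational power, and learns about $\I$ only through \emph{calls}. A call either submits a function to an $\alpha$-oracle or asks whether a set belongs to $\I$. The reduction has \emph{ratio $\rho$} on $v$ if, for every constraint $\I$ and every $\alpha$-oracle for $\I$, the expected value of its output is at least $\opt(v,\I)/\rho$. An infeasible output has value $0$.
\end{definition}

\section{An Efficient Reduction for Submodular Objectives}\label{sec:main}

This section presents the reduction \Red\ and proves the following theorem.

\begin{theorem}\label{thm:main}
Let $\I$ be any constraint, let $\alg$ be an $\alpha$-approximation algorithm for monotone submodular objectives over $\I$, and let $\eps\in(0,1]$. Then \Red\ is a $(4+\eps)\alpha$-approximation algorithm for non-negative submodular objectives over $\I$. It calls $\alg$ once. Apart from running $\alg$, it takes time polynomial in $n$, $1/\eps$ and the number of value queries made by $\alg$.
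\end{theorem}

A set $R\subseteq A$ splits every $T\subseteq A$ into the two disjoint candidates $T\cap R$ and $T\setminus R$. We call their average value the \emph{twin value} of $T$:
\[
\tw_R(T)=\tfrac12\big(v(T\cap R)+v(T\setminus R)\big)\,.
\]
The subroutine \TS\ samples a list of splits and uses it to define a function $u$ and a rule $\best$ for extracting a good subset. Neither is tabulated. Both are evaluated on demand from the stored list.

\medskip
\begin{algorithm}[H]
\DontPrintSemicolon\NoCaptionOfAlgo
$m=\lceil 200\,(n+\ln(1/\delta))/\eps^2\rceil$\;
Draw subsets $R_1,\dots,R_m$ of $A$ independently and uniformly at random\;
Define $h(T)=\frac1m\sum_{i=1}^m\tw_{R_i}(T)$\;
Define $u(S)=\min\{h(T): S\subseteq T\subseteq A\}$\;
Define $\best(S)$ as a set of largest value $v$ among $S\cap R_i$ and $S\setminus R_i$, for $i=1,\dots,m$\;
\Return $(u,\best)$
\caption{\TS$(A,v,\eps,\delta)$}
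\end{algorithm}
\medskip

The reduction lets the monotone algorithm optimize $u$, and returns the best candidate inside its answer.

\medskip
\begin{algorithm}[H]
\DontPrintSemicolon\NoCaptionOfAlgo
$(u,\best)=\TS(A,v,\eps/2,\eps/10)$\;
$S=\alg(u)$\;
\Return $\best(S)$
\caption{\Red$(A,v,\alg,\eps)$}
\end{algorithm}
\medskip

The properties of the subroutine do not involve the constraint, and we state them separately.

\begin{theorem}\label{thm:surrogate}
Every non-negative submodular function $v$ has a $4$-surrogate. Moreover, for $\eps\in(0,1]$ and $\delta\in(0,1)$, the output of $\TS(A,v,\eps,\delta)$ has the following properties.
\begin{enumerate}
\item[(i)] The function $u$ is non-negative, monotone and submodular, and it is normalized if $v$ is.
\item[(ii)] For every $S\subseteq A$ we have $\best(S)\subseteq S$ and $u(S)\le v(\best(S))\le\hat v(S)$.
\item[(iii)] Both $u(S)$ and $\best(S)$ can be computed exactly in time polynomial in $n$, $1/\eps$ and $\ln(1/\delta)$.
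\item[(iv)] With probability at least $1-\delta$, the function $u$ is a $(4+\eps)$-surrogate of $v$.
\end{enumerate}
\end{theorem}

Only (iv) depends on the outcome of the sampling. In particular, $\alg$ always receives an exact value oracle for a function that is exactly monotone and submodular. It need not tolerate any noise.

\subsection{Proving the Properties of \textsc{Twin-Reduce}}

We begin with the bound of Feige et al.~\cite{FMV11}, which we derive by applying the two-candidate argument to both halves of an optimal subset.

\begin{lemma}\label{lem:twin}
For every $R\subseteq A$, the function $\tw_R$ is submodular and $0\le\tw_R\le\hat v$. If $R$ is uniformly random, then $\E(\tw_R(T))\ge\hat v(T)/4$ for every $T\subseteq A$.
\end{lemma}

\begin{proof}
The maps $T\mapsto T\cap R$ and $T\mapsto T\setminus R$ commute with unions and intersections, so $\tw_R$ is submodular. Both candidates are subsets of $T$, so $0\le \tw_R(T)\le\hat v(T)$.

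Fix $T$ and a set $C\subseteq T$ with $v(C)=\hat v(T)$, and let $H=T\setminus C$. Put $C_1=C\cap R$, $C_2=C\setminus R$, $H_1=H\cap R$ and $H_2=H\setminus R$. Since $H_1$ and $H_2$ are disjoint, the sets $C_i\cup H_1$ and $C_i\cup H_2$ intersect in $C_i$. The two inequalities in \eqref{eq:basic} give
\[
v(C)\le v(C_1)+v(C_2)\le v(C_1\cup H_1)+v(C_1\cup H_2)+v(C_2\cup H_1)+v(C_2\cup H_2)\,.
\]
The candidates of $T$ under $R$ are $C_1\cup H_1$ and $C_2\cup H_2$. Under the symmetric difference $R'=R\,\triangle\,H$ they are $C_1\cup H_2$ and $C_2\cup H_1$. Hence $v(C)\le 2\,\tw_R(T)+2\,\tw_{R'}(T)$. As $R'$ is also uniformly distributed, taking expectations completes the proof.
\end{proof}

The next lemma shows that monotonicity costs nothing once a submodular function is bounded below in terms of the closure.

\begin{lemma}\label{lem:close}
Let $h$ be submodular and let $u(S)=\min_{T\supseteq S}h(T)$. Then $u$ is monotone and submodular, and $u\le h$. If $h\ge\hat v/\gamma$ on all sets, then $u\ge\hat v/\gamma$ on all sets.
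\end{lemma}

\begin{proof}
Monotonicity and $u\le h$ are immediate. For each $S$, choose $T_S\supseteq S$ with $u(S)=h(T_S)$. Then
\[
u(X)+u(Y)=h(T_X)+h(T_Y)\ge h(T_X\cup T_Y)+h(T_X\cap T_Y)\ge u(X\cup Y)+u(X\cap Y)\,,
\]
because $T_X\cup T_Y\supseteq X\cup Y$ and $T_X\cap T_Y\supseteq X\cap Y$. Finally, if $h\ge\hat v/\gamma$, then $u(S)=h(T_S)\ge\hat v(T_S)/\gamma\ge\hat v(S)/\gamma$, since $\hat v$ is monotone.
\end{proof}

The minimum in Lemma~\ref{lem:close} ranges over exponentially many sets, so the sampled splits must be good for all of them at once.

\begin{lemma}\label{lem:sample}
With probability at least $1-\delta$, the function $h$ in \TS\ satisfies $h(T)\ge\hat v(T)/(4+\eps)$ for all $T\subseteq A$.
\end{lemma}

\begin{proof}
Fix $T$ with $\hat v(T)>0$, as there is nothing to prove for other sets. By Lemma~\ref{lem:twin}, $\E(h(T))\ge\hat v(T)/4$, and changing one $R_i$ changes $h(T)$ by at most $\hat v(T)/m$. Note that $\frac14-\frac1{4+\eps}\ge\frac{\eps}{20}$. By Lemma~\ref{lem:mcd} with $\lambda=\eps\hat v(T)/20$, the inequality fails for $T$ with probability at most $\exp(-m\eps^2/200)\le\delta e^{-n}$. A union bound over the $2^n$ sets finishes the proof.
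\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surrogate}]
For the first statement, let $h(T)=\E(\tw_R(T))$ for a uniformly random $R$. By Lemma~\ref{lem:twin}, $h$ is submodular and $\hat v/4\le h\le\hat v$. Lemma~\ref{lem:close} turns it into a $4$-surrogate.

Now let $h$ and $u$ be as in \TS. The function $h$ is non-negative and submodular, and $h(\emptyset)=v(\emptyset)$, so (i) follows from Lemma~\ref{lem:close}. For (ii), observe that $u(S)\le h(S)$, that $h(S)$ is the average value of $2m$ subsets of $S$, and that $\best(S)$ is the best of these subsets. For (iii), evaluating $h$ or $\best$ takes $2m$ value queries, and $u(S)$ is the minimum of the submodular function $X\mapsto h(S\cup X)$, to which Theorem~\ref{thm:sfm} applies. Property (iv) follows from (i), (ii) and Lemmata~\ref{lem:close} and~\ref{lem:sample}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
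The output is a subset of $S\in\I$, so it is feasible. The running time follows from Theorem~\ref{thm:surrogate}(iii). With probability at least $1-\eps/10$, the function $u$ is a $(4+\eps/2)$-surrogate of $v$. For any such $u$, taking expectations over the random choices of $\alg$,
\[
\E\big(v(\best(S))\big)\ge\E(u(S))\ge\frac{\opt(u,\I)}{\alpha}\ge\frac{\opt(v,\I)}{(4+\eps/2)\,\alpha}\,.
\]
In all other cases the output has non-negative value. It remains to note that $(1-\eps/10)(4+\eps)\ge4+\eps/2$ for $\eps\le1$.
\end{proof}

\begin{remark}
If $v(\emptyset)>0$ and $\alg$ accepts only normalized functions, we run it on $u-u(\emptyset)$. An $\alpha$-approximation for this function is also one for $u$.
\end{remark}

\section{Allocation Problems}\label{sec:allocation}

A surrogate approximates the closure on every set, so it can replace $v$ in problems that are not themselves submodular maximization problems. Suppose that $k$ agents have normalized, non-negative submodular valuations $v_1,\dots,v_k$ on $2^A$. Let $\mathcal F$ be a non-empty family of tuples $(S_1,\dots,S_k)$ of subsets of $A$ that is closed under replacing any $S_i$ by a subset. The main example is the family of \emph{allocations}, that is, tuples of pairwise disjoint sets, where items may remain unallocated. Let $\Phi:\mathbb R_{\ge0}^k\to\mathbb R_{\ge0}$ be non-decreasing in each coordinate, with $\Phi(\lambda\mathbf x)=\lambda\Phi(\mathbf x)$ for all $\lambda>0$. The goal is to maximize $\Phi(v_1(S_1),\dots,v_k(S_k))$ over $\mathcal F$.

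\begin{theorem}\label{thm:multi}
If this problem has a polynomial-time $\alpha$-approximation algorithm for monotone submodular valuations in the value query model, then for every fixed $\eps\in(0,1]$ it has a polynomial-time $(4+\eps)\alpha$-approximation algorithm for non-negative submodular valuations in the same model.
\end{theorem}

\begin{proof}
For each agent $i$, let $(u_i,\best_i)=\TS(A,v_i,\eps/2,\eps/(10k))$. Run the monotone algorithm on $u_1,\dots,u_k$ to get $(S_1,\dots,S_k)$, and return $(\best_1(S_1),\dots,\best_k(S_k))$. This tuple lies in $\mathcal F$. By Theorem~\ref{thm:surrogate}(ii), its objective value is at least $\Phi(u_1(S_1),\dots,u_k(S_k))$. With probability at least $1-\eps/10$, we have $u_i\ge v_i/(4+\eps/2)$ on all sets and for all $i$. In that case, the two properties of $\Phi$ imply that the optimum for the $u_i$ is at least the optimum for the $v_i$ divided by $4+\eps/2$. We conclude as in the proof of Theorem~\ref{thm:main}.
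\end{proof}

The \emph{weighted Nash social welfare} of an allocation is $\prod_i v_i(S_i)^{w_i}$, for given positive weights with sum $1$. Bei et al.~\cite{BFHLZ25} give a randomized polynomial-time $(3.56+\eps)$-approximation for monotone submodular valuations and any fixed $\eps>0$. Treating the closures as general XOS functions does not lead to a constant ratio with value queries \cite{BBKS20}, and the constant ratio of Dobzinski et al.~\cite{DLRV24} for equal weights uses demand queries. Theorem~\ref{thm:multi} avoids both issues.

\begin{corollary}
For every fixed $\eps>0$, weighted Nash social welfare with non-negative submodular valuations has a randomized polynomial-time $(14.24+\eps)$-approximation in the value query model.
\end{corollary}

The \emph{maximin share} of a valuation $v$ is $\mathrm{mms}(v)=\max\min_j v(B_j)$, where the maximum is over all allocations $(B_1,\dots,B_k)$. For monotone submodular valuations, Ghodsi et al.~\cite{GHSSY18} compute in polynomial time, with value queries, an allocation that gives every agent at least a third of her maximin share.

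\begin{corollary}
For non-negative submodular valuations and fixed $\eps,\delta\in(0,1)$, a polynomial-time algorithm with value queries finds, with probability at least $1-\delta$, an allocation that gives every agent $i$ value at least $\mathrm{mms}(v_i)/(12+\eps)$.
\end{corollary}

\begin{proof}
Let $(u_i,\best_i)=\TS(A,v_i,\eps/3,\delta/k)$. With probability at least $1-\delta$, we have $\mathrm{mms}(u_i)\ge\mathrm{mms}(v_i)/(4+\eps/3)$ for all $i$. Run the algorithm of \cite{GHSSY18} on the $u_i$ to get $(S_1,\dots,S_k)$, and give $\best_i(S_i)$ to agent $i$. Her value is at least $u_i(S_i)\ge\mathrm{mms}(u_i)/3$.
\end{proof}

\section{Partially Monotone Objectives}\label{sec:partial}

The loss is smaller if $v$ is close to monotone. For a rational $\mu\in[0,1]$, we call $v$ \emph{$\mu$-monotone} if $v(Y)\ge\mu\cdot v(X)$ whenever $X\subseteq Y$. In the terminology of \cite{MF22}, its monotonicity ratio is at least $\mu$. Every non-negative function is $0$-monotone. Define $\gamma_\mu\in[1,4]$ by
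\begin{equation}\label{eq:gamma}
\frac1{\gamma_\mu}=\max_{x\in[0,1]}x\big(1-(1-\mu)x\big)\,,\qquad\text{that is,}\qquad
\gamma_\mu=\begin{cases}4(1-\mu)&\text{if }\mu\le1/2,\\ 1/\mu&\text{if }\mu\ge1/2.\end{cases}
\end{equation}

\begin{theorem}\label{thm:partial}
Suppose that $\mu$ is given and the objectives are $\mu$-monotone. After a change of the sampling step, Theorems~\ref{thm:main}, \ref{thm:surrogate} and~\ref{thm:multi} hold with $\gamma_\mu$ in place of $4$.
\end{theorem}

We need the following form of the sampling bound.

\begin{lemma}[Feige et al.~\cite{FMV11}]\label{lem:fmv}
Let $v$ be submodular, let $X,Y$ be disjoint, and let $Q$ contain each element of $X\cup Y$ independently with probability $x$. Then
\[
\E(v(Q))\ge(1-x)^2v(\emptyset)+x(1-x)\big(v(X)+v(Y)\big)+x^2v(X\cup Y)\,.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:partial}]
Let $x$ attain the maximum in \eqref{eq:gamma}. Let each $R_i$ contain every element independently with probability $x$, and replace $\tw_R(T)$ by $v(T\cap R)$ in the definition of $h$. This is again a submodular function of $T$ with values in $[0,\hat v(T)]$. For $C\subseteq T$ with $v(C)=\hat v(T)$, Lemma~\ref{lem:fmv} with $X=C$ and $Y=T\setminus C$ gives
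\[
\E(v(T\cap R))\ge x(1-x)v(C)+x^2v(T)\ge\big(x(1-x)+\mu x^2\big)v(C)=\hat v(T)/\gamma_\mu\,.
\]
This replaces Lemma~\ref{lem:twin}. The remaining proofs use the constant $4$ only in the inequalities $\frac1\gamma-\frac1{\gamma+\eps}\ge\frac\eps{20}$ and $(1-\frac\eps{10})(\gamma+\eps)\ge\gamma+\frac\eps2$, which hold for all $\gamma\in[1,4]$ and $\eps\in(0,1]$.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

We now show that the factors in Sections~\ref{sec:main} and~\ref{sec:partial} are optimal. Fix a rational $\mu\in[0,1]$. A reader interested only in the factor $4$ may set $\mu=0$ throughout.

\begin{theorem}\label{thm:lb-surrogate}
For every positive $\gamma<\gamma_\mu$, there is a $\mu$-monotone submodular function that has no $\gamma$-surrogate. For $\mu=0$, it is the directed cut function of a weighted acyclic digraph.
\end{theorem}

This does not yet bound the power of reductions, which may use many different functions, chosen adaptively, none of which is a surrogate. The second theorem rules this out as well.

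\begin{theorem}\label{thm:lb-blackbox}
For every $\alpha>1$ and every positive $\rho<\gamma_\mu\alpha$, there is a constant $c>0$ with the following property. For infinitely many $n$, there is a $\mu$-monotone submodular function on $n$ elements on which no black-box reduction with at most $2^{cn}$ calls has ratio $\rho$.
\end{theorem}

Both proofs use the same instance, which we describe first.

\subsection{A Tree That Misleads Monotone Functions}

A digraph with non-negative arc weights $w$ defines a function on sets of vertices,
\begin{equation}\label{eq:digraph}
X\ \longmapsto\sum_{\text{arcs }(y,z)}w(y,z)\cdot\one[y\in X]\cdot\big(1-(1-\mu)\one[z\in X]\big)\,.
\end{equation}
It equals $\mu$ times the total out-weight of the vertices in $X$, plus $1-\mu$ times the weight of the directed cut leaving $X$. Hence it is normalized, non-negative and submodular. It is also $\mu$-monotone, because the term of an arc $(y,z)$ is zero if $y\notin X$ and lies between $\mu\, w(y,z)$ and $w(y,z)$ otherwise.

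Fix an integer $r\ge2$ and set
\[
t=r^2,\qquad L=t-r+1,\qquad\omega=\frac{r(r-1)}2,\qquad D=\frac{r^3(r+3)}{2\gamma_\mu}\,.
\]
The \emph{template} is the digraph on $\{1,\dots,t\}$ that has, for all $i<j$, an arc from $j$ to $i$ of weight $w_{ji}=\max\{0,\,r-(j-i)\}$. Every vertex has out-weight at most $\omega$. The $L$ vertices $j\ge r$ have out-weight exactly $\omega$, and the vertices $j\le t-r+1$ have in-weight exactly $\omega$.

\begin{lemma}\label{lem:template}
The function \eqref{eq:digraph} of the template is at most $D$ on every set.
\end{lemma}

\begin{proof}
Fix $X\subseteq\{1,\dots,t\}$. Let $\kappa^+$ and $\kappa^-$ be the total weights of the arcs leaving and entering $X$. Consider the $t+r-1$ intervals $J$ of $r$ consecutive integers that meet $\{1,\dots,t\}$, and let $x_J=|X\cap J|/r$. A pair $i<j$ of vertices lies in exactly $w_{ji}$ of these intervals, so
\[
\kappa^++\kappa^-\le r^2\sum_Jx_J(1-x_J)\,.
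\]
The difference $\kappa^+-\kappa^-$ is the sum, over the vertices of $X$, of out-weight minus in-weight. Only the last $r-1$ vertices can contribute a positive amount, so $\kappa^+-\kappa^-\le(r-1)\omega\le r^3/2$. Finally, each vertex lies in $r$ intervals, so the total out-weight of $X$ is at most $\omega|X|\le\frac{r^2}2\sum_Jx_J$. The value of $X$ is therefore at most
\[
\frac{r^2}2\sum_J\big(\mu x_J+(1-\mu)x_J(1-x_J)\big)+\frac{r^3}4\ \le\ \frac{r^2(t+r)}{2\gamma_\mu}+\frac{r^3}{\gamma_\mu}\ =\ D\,,
\]
where we used \eqref{eq:gamma} and $\gamma_\mu\le4$.
\end{proof}

Next fix an integer $d\ge L$, and take the complete $d$-ary tree of depth $t$. Let $G$ be the set of its nodes other than the root. For every node of $G$ at depth $j$ and each of its ancestors at a depth $i$ with $1\le i<j$, add an arc of weight $w_{ji}$ from the node to the ancestor. The resulting digraph is acyclic. Let $v_G$ be its function \eqref{eq:digraph}.

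A \emph{branch} is the set of the $t$ nodes of $G$ on a root-to-leaf path. A \emph{brood} is the set of all $d$ children of one node, provided these children have depth at least $r$. A branch induces a copy of the template and no arc leaves it. A brood contains no arc, and each of its nodes has out-weight $\omega$. Thus
\begin{equation}\label{eq:values}
\hat v_G(P)\le D\ \text{ for every branch }P,\qquad v_G(C)=d\omega\ \text{ for every brood }C\,.
\end{equation}
A \emph{random branch} is chosen uniformly. A \emph{random brood} is obtained by choosing a random branch and an independent uniform $j\in\{r,\dots,t\}$, and taking the children of the node at depth $j-1$ of the branch.

\begin{lemma}\label{lem:dominate}
Let $P$ be a random branch and $C$ a random brood. Every non-negative monotone submodular function $g$ on $2^G$ satisfies $\E(g(C))\le(1+d/L)\,\E(g(P))$.
\end{lemma}

\begin{proof}
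Let $P_j$ consist of the nodes of $P$ at depth at most $j$. For $j\in\{r,\dots,t\}$, let $C_j$ be the set of children of the node of $P$ at depth $j-1$. Monotonicity and submodularity give
\[
g(C_j)\le g(P_{j-1}\cup C_j)\le g(P)+\sum_{y\in C_j}g(\{y\}\,|\,P_{j-1})\,.
\]
Conditioned on $P_{j-1}$, the next node of $P$ is uniform in $C_j$. Hence
\[
\E(g(C_j))\le\E(g(P))+d\cdot\E\big(g(P_j)-g(P_{j-1})\big)\,.
\]
Now average over the $L$ values of $j$. The differences add up to $g(P)-g(P_{r-1})\le g(P)$.
\end{proof}

The quality of the instance is measured by
\begin{equation}\label{eq:theta}
\theta=\Big(1+\frac Ld\Big)\frac D{L\omega}\ \le\ \Big(1+\frac Ld\Big)\frac{r(r+3)}{(r-1)^2}\cdot\frac1{\gamma_\mu}\,,
\end{equation}
where the inequality uses $L\ge r(r-1)$. By choosing first $r$ and then $d$ large enough, we can make $\theta$ smaller than any given number above $1/\gamma_\mu$.

\begin{proof}[Proof of Theorem~\ref{thm:lb-surrogate}]
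Choose $r$ and $d$ so that $\theta<1/\gamma$, and suppose that $u$ is a $\gamma$-surrogate of $v_G$. By \eqref{eq:values} and Lemma~\ref{lem:dominate},
\[
d\omega/\gamma\le\E(u(C))\le(1+d/L)\,\E(u(P))\le(1+d/L)\,D\,.
\]
Dividing by $d\omega$ gives $1/\gamma\le\theta$, a contradiction.
\end{proof}

\subsection{Hiding the Optimum from a Reduction}

\begin{proof}[Proof of Theorem~\ref{thm:lb-blackbox}]
Choose $r$ and $d$ so that $\theta/\alpha<1/\rho$. Let $W$ be the total arc weight in $G$, and let $p=L/(L+d)\le1/2$. Since $D/(pd\omega)=\theta$, we can fix a small $\eta\in(0,1)$ such that
\begin{equation}\label{eq:eta}
\frac{\eta W+D/\alpha}{(1-\eta)\,pd\omega}<\frac1\rho\,.
\end{equation}
All these quantities are constants from now on.

For a large integer $N$, let $A$ be the union of disjoint copies $G_1,\dots,G_N$ of $G$, so that $n=N|G|$. Let $v$ be the function \eqref{eq:digraph} of this union. Put $K=\lceil\eta N\rceil$ and $b=\lceil N/\alpha\rceil$, both of which are at most $N$. Let $\I_0$ consist of all sets that are contained in a union of at most $K$ copies and at most $b$ branches. By \eqref{eq:basic} and \eqref{eq:values},
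\begin{equation}\label{eq:bad}
v(X)\le KW+bD\qquad\text{for all }X\in\I_0\,.
\end{equation}
Independently for each $\ell$, let $O_\ell$ be a random brood of $G_\ell$ with probability $p$, and empty otherwise. The hidden solution is $O=O_1\cup\dots\cup O_N$, and the constraint is $\I_O=\I_0\cup2^O$. The main step is to show that a fixed monotone function is very unlikely to force the oracle to reveal $O$.

\begin{claim}\label{claim:hide}
For every non-negative monotone submodular function $g$ on $2^A$,
\[
\Pr\big(g(O)>\alpha\cdot\opt(g,\I_0)\big)\le\exp\big(-2(\alpha-1)^2\eta^2N\big)\,.
\]
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:hide}]\renewcommand{\qedsymbol}{$\triangleleft$}
Select $K$ copies greedily, each time adding a copy of largest marginal value under $g$. Let $Y$ be their union and let $\tau=g(Y)/K$. The $K$ gains add up to at most $g(Y)$. By submodularity and the greedy choice, each gain is at least $g(G_\ell\,|\,Y)$, for every $\ell$. Hence $g(G_\ell\,|\,Y)\le\tau$ for all $\ell$. Let $Z=g(O\,|\,Y)$. Changing one $O_\ell$ changes $Z$ by at most $g(G_\ell\,|\,Y)\le\tau$.

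We next compare $Z$ with the value of branches. Let $P^\ell$ be a random branch of $G_\ell$, independent of everything else. For any fixed set $H$, the function $g(\,\cdot\,|\,H)$ is normalized, monotone and submodular. Lemma~\ref{lem:dominate} and the choice of $p$ give
\[
\E\big(g(O_\ell\,|\,H)\big)\le p\,(1+d/L)\,\E\big(g(P^\ell\,|\,H)\big)=\E\big(g(P^\ell\,|\,H)\big)\,.
\]
Apply this for $\ell=1,\dots,N$, conditioning on $H=Y\cup P^1\cup\dots\cup P^{\ell-1}\cup O_{\ell+1}\cup\dots\cup O_N$. It shows that replacing $O_\ell$ by $P^\ell$ does not decrease the expected value, and so $\E(Z)\le\E(g(P^1\cup\dots\cup P^N\,|\,Y))$. Fix $N$ branches whose union has marginal value at least $\E(Z)$ with respect to $Y$, and add them to $Y$ in greedy order. Their gains are non-increasing, so the union $Q$ of the first $b$ of them satisfies $g(Q\,|\,Y)\ge\frac bN\E(Z)\ge\E(Z)/\alpha$. As $Y\cup Q\in\I_0$, we get
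\[
\alpha\cdot\opt(g,\I_0)\ge\alpha\cdot g(Y)+\E(Z)\,.
\]
On the other hand, $g(O)\le g(Y)+Z$. The event in the claim thus implies $Z-\E(Z)>(\alpha-1)K\tau$. If $\tau=0$, then $Z$ is identically zero and this is impossible. Otherwise, by Lemma~\ref{lem:mcd}, it has probability at most $\exp(-2(\alpha-1)^2K^2/N)$, and $K\ge\eta N$.
\end{proof}

For every $g$, fix a maximizer $X_g$ of $g$ over $\I_0$. Our oracle for $\I_O$ answers $g$ with $X_g$ if $g(O)\le\alpha\cdot g(X_g)$, and with $O$ otherwise. It is an $\alpha$-oracle, because $\opt(g,\I_O)=\max\{g(X_g),g(O)\}$ by monotonicity.

Consider a reduction that makes at most $q$ calls, and fix its random bits. Its \emph{reference run} is the run on $\I_0$ in which every function $g$ is answered by $X_g$. This run does not depend on $O$. We say that $O$ is \emph{exposed} if
\begin{itemize}
\item some function $g$ submitted in the reference run has $g(O)>\alpha\cdot g(X_g)$, or
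\item some set outside $\I_0$ that the reference run tests for membership, or outputs, is a subset of $O$.
\end{itemize}
A set outside $\I_0$ meets more than $K$ copies, so it is contained in $O$ with probability at most $p^K\le2^{-\eta N}$. Together with Claim~\ref{claim:hide}, this shows that $O$ is exposed with probability at most
\[
(q+1)\cdot\max\big\{2^{-\eta N},\ \exp(-2(\alpha-1)^2\eta^2N)\big\}\,.
\]
For $q=2^{cn}$ and a small enough constant $c>0$, this tends to $0$ as $N$ grows. If $O$ is not exposed, then the run on $\I_O$ receives the same answers as the reference run, by induction on the calls. Its output is then either infeasible or in $\I_0$, so by \eqref{eq:bad} it has value at most $KW+bD$.

By Lemma~\ref{lem:mcd}, at least $(1-\eta)pN$ of the sets $O_\ell$ are non-empty, except with probability at most $\exp(-2\eta^2p^2N)$. In that case $\opt(v,\I_O)\ge v(O)\ge(1-\eta)pNd\omega$. Also, $\opt(v,\I_O)$ is always positive, since $\I_0$ contains a brood. Taking expectations over both $O$ and the random bits, we obtain
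\[
\E\left(\frac{\text{value of the output}}{\opt(v,\I_O)}\right)\le\frac{KW+bD}{(1-\eta)\,pNd\omega}+o(1)=\frac{\eta W+D/\alpha}{(1-\eta)\,pd\omega}+o(1)\,.
\]
The $o(1)$ terms do not depend on the reduction. By \eqref{eq:eta}, the right-hand side is below $1/\rho$ for all large $N$. Hence there is an $O$ for which the expected value of the output is less than $\opt(v,\I_O)/\rho$.
\end{proof}

\begin{remark}
The assumption $\alpha>1$ cannot be dropped in the model of Definition~\ref{def:blackbox}. For a threshold $\lambda$, let $g_\lambda(S)$ count the sets $T$ with $\hat v(T)<\lambda$ and $S\not\subseteq T$. This is a coverage function, and it counts all sets $T$ with $\hat v(T)<\lambda$ if and only if $\hat v(S)\ge\lambda$. With an exact oracle and unlimited computation, binary search over the values of $v$ thus finds an optimal solution in $O(n)$ calls.
\end{remark}

\section{Discussion}\label{sec:disc}

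For downward-closed constraints, dropping monotonicity costs at most a factor of $4+\eps$ in the approximation ratio, and black-box reductions cannot do better. Better ratios for a particular problem must therefore use something more about the constraint or the algorithm.

Our reduction is randomized, although the randomness is confined to the list of splits. We do not know whether a surrogate with a constant factor can be constructed deterministically in polynomial time. If one fixed list of polynomial length worked for all objectives, it would answer the question of Chekuri, Ueltzen and Vondr\'ak \cite{CUV26} on universal set families. A deterministic construction could also choose its list adaptively, so it may be easier to obtain.

Finally, evaluating the surrogate requires minimizing a submodular function over the whole ground set. This is slow in practice, and it is not possible when $v$ can be queried only on elements that have already arrived. It would be interesting to find reductions of the same generality for the streaming and secretary models.

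\end{document}
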